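# Lavrentiev's estimate on rectifiable curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lavrentiev's estimate for harmonic measure holds on the intersection of any rectifiable curve with the boundary of any simply connected domain. We also prove that the Hayman–Wu constant for curves with Ahlfors constant $M$ is of order $M\log M$. Both bounds are best possible apart from an absolute factor.

## 1 Introduction

This paper concerns the harmonic measure that a simply connected plane domain can place on, or near, a given curve. We first explain the two questions and the tools we use.

Suppose that $\partial D$ has finite length $L$ and that $\operatorname{dist}(z,\partial D)\ge1$. Lavrentiev [La] showed that the harmonic measure of a set $E\subset\partial D$ of length $|E|$ satisfies
$$h_D(z,E)\le c\,\frac{\log(2+L)}{\log(2+1/|E|)}.\tag{1.1}$$
In the local version of the problem, $\partial D$ is arbitrary and we know only that $E$ lies on a curve $\Gamma$ of length $L$. That $|E|=0$ forces $h_D(z,E)=0$ was proved by Øksendal [Ok] for lines, by Kaufman and Wu [KW] for chord-arc curves, and by Bishop and Jones [BJ] for all rectifiable curves. See [AAM] for extensions of this qualitative statement to higher dimensions.

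The best quantitative form known to us goes back to [BJ] (see also [Bi]). It has $h/(1+|\log h|)$ in place of $h=h_D(z,E)$ on the left of (1.1). To our knowledge it has remained open whether (1.1) itself holds in this generality. We prove that it does, without using the Bishop–Jones theorem.

The second question concerns the part of $\Gamma$ inside $D$. Hayman and Wu [HW] proved that a Riemann map $f$ of $D$ onto the unit disk sends $\Gamma\cap D$ to a set of bounded length when $\Gamma$ is a line. Ivanisvili [Iv] recently showed that the best bound is $\pi^2$. Higher integrability of $f'$ on lines is due to Fernández, Heinonen and Martio [FHM]. Bishop and Jones [BJ] showed that the length is bounded precisely when $\Gamma$ is Ahlfors regular. We determine how the bound depends on the Ahlfors constant.

One step of our proof uses a lemma from the work of Field and Lawler [FL] on the probability that an SLE curve retreats from its target. They had to add up contributions from all the crosscuts of a domain that lie on one circle. By comparing a Brownian path with its mirror image, they showed that the sum of the hitting probabilities is at most twice the probability of hitting the circle. We use their lemma for the same purpose in a different return problem. We show, uniformly in the starting point, that a Brownian motion is unlikely to return to a suitable enlargement of $\Gamma$ with $|f'|$ having grown greatly on the way.

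Two classical ideas also enter. One is the treatment of $\log|f'|$ as a martingale, together with the covering of the set where it is large [Ma, Po1]. The other is Jones's decomposition into Lipschitz domains [Jo], which is also an ingredient of [BJ].

Here are the statements. Throughout, $D\subsetneq\mathbb C$ is a simply connected domain and $\delta(z)=\operatorname{dist}(z,\partial D)$. Both $|E|$ and $ds$ refer to one-dimensional Hausdorff measure. A continuum is a compact connected set with more than one point.

**Theorem 1.1.** *There exists $c<\infty$ such that if $z\in D$, $\delta(z)\ge1$, and $\Gamma$ is a continuum with $|\Gamma|=L<\infty$, then the restriction of $h_D(z,\cdot)$ to $\Gamma$ has a density $p$ with respect to length, and*
$$\int_\Gamma p\log^+p\,ds\le c\log(2+L).$$
*In particular, (1.1) holds for every Borel set $E\subset\Gamma$.*

For $M\ge2$, we call a closed connected set *$M$-regular* if its intersection with every disk of radius $r$ has length at most $Mr$.

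**Theorem 1.2.** *There exists $c<\infty$ such that if $\Gamma$ is $M$-regular and $f$ maps $D$ conformally onto the unit disk, then*
$$|f(\Gamma\cap D)|\le c\,M\log M.$$
*More generally, if $\delta(f^{-1}(0))=1$ and $0\le\epsilon\le1/(c\log M)$, then*
$$\int_{\Gamma\cap D}|f'|^{1+\epsilon}\,ds\le c\,M\log M.\tag{1.2}$$

This carries the lemma of Field and Lawler over from circles to regular curves.

**Corollary 1.3.** *Let $\Gamma$ be an $M$-regular simple curve, and stop a Brownian motion when it leaves $D$. The expected number of crosscuts of $D$ on $\Gamma$ that it visits is at most $c\,M\log M$ times the probability that it visits $\Gamma\cap D$.*

Neither theorem can be improved.

**Theorem 1.4.** *There exists $c<\infty$ with the following properties.*

*(a) If $L\ge c$ and $0<t\le1/L$, there are $D$, $z$ and $E\subset\partial D$ with $\delta(z)=1$, $|\partial D|\le L$, $|E|\le t$ and*
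$$h_D(z,E)\ge\frac{\log L}{c\log(1/t)}.$$

*(b) If $M\ge c$, the supremum of the integral in (1.2) over $D,f,\Gamma$ is at least $c^{-1}M\log M$ when $\epsilon=0$. It is infinite when $\epsilon\ge c/\log M$.*

## 2 Definitions and notation

The letter $c$ stands for a positive absolute constant whose value may change from line to line. We write $\Delta(z,r)$ for an open disk, $\mathbb D=\Delta(0,1)$ and $\mathbb T=\partial\mathbb D$. A *boundary disk* is a disk centered on $\mathbb T$.

For a closed dyadic arc $I\subset\mathbb T$ of generation $n$, put $\ell(I)=2^{-n}$ and
$$S_I=\{r\zeta:\zeta\in I,\ 1-\ell(I)\le r<1\},\qquad T_I=\{x\in S_I:|x|\le1-\ell(I)/2\}.$$
The sets $T_I$ cover $\mathbb D$.

Let $B$ be a complex Brownian motion, $\tau$ its exit time from $D$, and $\sigma_K=\inf\{t\ge0:B_t\in K\}$. The letter $f$ always denotes a conformal map of $D$ onto $\mathbb D$, and $f_z$ denotes one that sends $z$ to $0$. Koebe's theorems give
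$$\tfrac14(1-|f(w)|^2)\le\delta(w)|f'(w)|\le1-|f(w)|^2,\tag{2.1}$$
and show that $\log|f'|$ varies by at most $c$ on $\Delta(w,\delta(w)/2)$.

We recall some standard hitting estimates [GM]. If a closed connected set $K$ comes within distance $r$ of $z$ and is not contained in $\Delta(z,R)$, then Beurling's estimate says that
$$\mathbf P^z\{B\text{ leaves }\Delta(z,R)\text{ by time }\sigma_K\}\le c\,(r/R)^{1/2}.\tag{2.2}$$
This applies to the components of $\mathbb C\setminus D$, all of which are unbounded. Its inward form gives
$$\mathbf P^z\{\sigma_{\Delta(\xi,r)}\le\tau\}\le c\,(r/\delta(z))^{1/2},\qquad\xi\in\partial D.\tag{2.3}$$
Next, start Brownian motion at $0$ and stop it on $\mathbb T$. For a boundary disk $\Delta$ and a crosscut $\eta$ of $\mathbb D$,
$$\mathbf P\{\text{hit }\Delta\}\le c\operatorname{diam}\Delta,\qquad \mathbf P\{\text{hit }\eta\}\asymp\operatorname{diam}\eta.\tag{2.4}$$
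The first of these and (2.1) imply
$$\mathbf P^z\{\sigma_{\Delta(w,\delta(w)/2)}<\tau\}\le c\,\delta(w)|f_z'(w)|.\tag{2.5}$$

For $t<\tau$ let
$$Y_t=\log|f'(B_t)|,\qquad Y^z_t=\log|f_z'(B_t)|.$$
These are continuous local martingales. Hence, almost surely, each has a finite limit at $\tau$ as soon as it is bounded on one side. We write $Y_\tau$ for the limit when it exists and is finite.

The choice of $f$ matters little:
$$\mathbf P^z\Big\{\sup_{t<\tau}\big[(Y_t-Y_0)-(Y^z_t-Y^z_0)\big]>k\Big\}\le c\,e^{-k/2}.\tag{2.6}$$
Indeed, the expression in brackets equals $-2\log|1+af_z(B_t)|$ for some $a\in\mathbb D$. It exceeds $k$ only when $f_z(B_t)$ lies in a fixed boundary disk of radius $ce^{-k/2}$.

The following is the case of [FL, Corollary 4.2] that we need.

**Proposition 2.1** (Field–Lawler). *If $C$ is a circle and $\mathcal S$ is the collection of crosscuts of $D$ contained in $C$, then for $w\in D$,*
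$$\sum_{\eta\in\mathcal S}\mathbf P^w\{\sigma_\eta<\tau\}\le2\,\mathbf P^w\{\sigma_C<\tau\}.$$

The reason is that a path from one crosscut to another, together with its reflection in $C$, separates $\partial D$. So at most one of the two paths stays in $D$.

A *$c_0$-Lipschitz domain* is a translated and dilated copy of $\{re^{i\theta}:0\le r<r(\theta)\}$, where $r(\theta)$ is $c_0$-Lipschitz and takes values in $[(1+c_0)^{-1},1]$. Call a continuum $\Lambda$ a *net* if the bounded components of $\mathbb C\setminus\Lambda$ are $c_0$-Lipschitz domains and the unbounded component is the exterior of a disk.

**Proposition 2.2** (Jones). *For a suitable absolute constant $c_0$, every continuum $\Gamma$ of finite length is contained in a net $\Lambda$ with $|\Lambda|\le c\,|\Gamma|$.*

This is [Jo, Theorem 2], applied to the bounded complementary components after a surrounding circle and a connecting segment have been added to $\Gamma$. See also [GM, Chapter X].

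Let $W$ be a complementary component of a net. Then $\partial W$ is $c$-regular, and there is an absolute $\alpha>0$ such that
$$h_W(z,E)\le c\left(\frac{|E|}{\operatorname{dist}(z,\partial W)\wedge\operatorname{diam}\partial W}\right)^{\alpha},\qquad z\in W,\ E\subset\partial W.\tag{2.7}$$
For the exterior of a disk this is read off from the Poisson kernel. For a Lipschitz domain it is a form of the $A_\infty$ property of harmonic measure [La, JK]. To see this, let $d=\operatorname{dist}(z,\partial W)$ and $N\ge2$. The part of $E$ outside $\Delta(z,Nd)$ has harmonic measure at most $cN^{-1/2}$. By the $A_\infty$ property and a Harnack chain, the rest has harmonic measure at most $cN^c(|E|/d)^{1/c}$. Optimizing in $N$ gives (2.7).

## 3 Returns to a rectifiable curve

A curve of finite length is seldom met at places where $|f_z'|$ is small. We need this both inside the domain and on its boundary.

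**Lemma 3.1.** *If the continuum $\Lambda$ meets $\mathbb C\setminus D$, then for all $z\in D$ and $\lambda\in\mathbb R$,*
$$\mathbf P^z\{B_t\in\Lambda\text{ and }Y^z_t\le\lambda\text{ for some }t<\tau\}\le c\,e^{\lambda}|\Lambda|.$$

*Proof.* By the Vitali covering lemma, the set $\{w\in\Lambda\cap D:|f_z'(w)|\le e^\lambda\}$ contains points $w_j$ such that the disks $\Delta(w_j,\delta(w_j)/10)$ are disjoint and the disks $\Delta(w_j,\delta(w_j)/2)$ cover the set. Since $\Lambda$ is connected and leaves each of the smaller disks, $\sum\delta(w_j)\le10|\Lambda|$. Now sum (2.5) over $j$. ∎

The boundary version is classical (compare [Po2, Chapter 6]). We include a proof.

**Lemma 3.2.** *For every Borel set $E$ and $\lambda\in\mathbb R$,*
$$\mathbf P^z\{B_\tau\in E,\ Y^z_\tau\text{ exists},\ Y^z_\tau\le\lambda\}\le c\,e^\lambda|E|.$$

*Proof.* Let $\varphi=f_z^{-1}$ and $\zeta=\lim_{t\uparrow\tau}f_z(B_t)$. The point $\zeta$ is uniform on $\mathbb T$.

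The real and imaginary parts of $\log f_z'(B_t)$ have the same quadratic variation, so almost surely they converge together. The functions $\varphi$ and $\log\varphi'$ are normal. By the Lehto–Virtanen theorem [Po2, Chapter 4], a limit of either along a curve ending at $\zeta$ is also its radial limit. It therefore suffices to bound the length of the set $F$ of points $\zeta$ at which both radial limits exist, $\varphi(\zeta)\in E$ and $e^{-\lambda}\le|\varphi'(\zeta)|<\infty$.

Let $F_n$ consist of those $\zeta\in F$ with $\frac12\le|\varphi'(r\zeta)/\varphi'(\zeta)|\le2$ whenever $1-r\le1/n$. Then $F_n$ increases to $F$. Cover $E$ by sets $E_j$ of diameters $0<d_j\le e^{-\lambda}/n$.

If $\zeta\in F_n$ and $\varphi(\zeta)\in E_j$, define $r$ by $(1-r)|\varphi'(\zeta)|=d_j$, and let $w=\varphi(r\zeta)$. Then
$$1-r\le e^\lambda d_j,\qquad\operatorname{dist}(w,E_j)\le2d_j,\qquad\delta(w)\ge d_j/8.$$
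These points $w$ lie in at most $c$ squares of diameter $d_j/20$. If two of them share a square, Koebe's theorems show that the corresponding points $\zeta$ are within $ce^\lambda d_j$ of each other. Hence $|F_n|\le ce^\lambda\sum d_j$. Take the infimum over covers and let $n\to\infty$. ∎

The next lemma points the other way. A path that returns to a net is unlikely to do so after $|f'|$ has grown. The estimate is uniform in the starting point and does not involve the length of the net.

**Lemma 3.3.** *There exist $c<\infty$ and $0<\beta\le1/2$ such that for every net $\Lambda$, every $z\in D$, every $f$ and every $k>0$,*
$$\mathbf P^z\{\sigma_\Lambda\le\tau\text{ and }Y_t-Y_0>k\text{ for some }t<\sigma_\Lambda\}\le c\,e^{-\beta k}.$$

The proof is in Section 4. Together, the three lemmas say that once $Y$ has become very negative, the path will probably never meet the net again. So the relevant part of $Y$ behaves like a martingale bounded below, and such a martingale is bounded in $L^1$. We now make this precise.

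Given a net $\Lambda$, call $t$ a *contact time* if $t\le\tau$ and $B_t\in\Lambda$.

**Proposition 3.4.** *Suppose that $\delta(z)=1$, $f=f_z$, and $\Lambda$ is a net of length $L<\infty$ that meets $\mathbb C\setminus D$. Let $Y^*$ be the supremum of $Y_t^+$ over those $t<\tau$ for which $[t,\tau]$ contains a contact time, with $Y^*=0$ if there are none. Then*
$$\mathbf P^z\{Y^*>\lambda\}\le c\,\lambda^{-1}\log(2+L),\qquad\lambda>0.\tag{3.1}$$
*Moreover, $Y_\tau$ exists almost surely on $\{B_\tau\in\Lambda\}$, and*
$$\mathbf E^z[Y_\tau^+;\,B_\tau\in\Lambda]\le c\log(2+L).\tag{3.2}$$

*Proof.* By (2.1), $-\log4\le Y_0\le0$. For $i\ge0$ let
$$m_i=2^{i+2}\log(2+L),\qquad\theta_i=\inf\{t<\tau:Y_t=-m_i\},$$
and let $\rho_i$ be the first contact time at or after $\theta_i$. Times that do not occur are infinite. Put $\rho_{-1}=0$.

If $\rho_i<\infty$, let $Z_i$ be the supremum of $Y^+$ on $[\theta_i,\rho_i)$. Set $Z_i=0$ if $\rho_i=\infty$ or the interval is empty. Lemma 3.3 at time $\theta_i$ gives $\mathbf P\{Z_i>k\}\le ce^{-\beta(m_i+k)}$, and so
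$$\mathbf E[Z_i]\le c\,e^{-\beta m_i}.\tag{3.3}$$

If $\rho_i<\infty$, then almost surely one of the following occurs:

- $Y$ exceeds $-m_i/2$ during $[\theta_i,\rho_i)$;
- $\rho_i<\tau$ and $Y_{\rho_i}\le-m_i/2$;
- $\rho_i=\tau$, and $Y_\tau$ exists and is at most $-m_i/2$.

These events are controlled by Lemmas 3.3, 3.1 and 3.2 respectively. Since $L\le e^{m_i/4}$,
$$\mathbf P\{\rho_i<\infty\}\le c\,e^{-\beta m_i/2}+c\,L\,e^{-m_i/2}\le c\,e^{-\beta m_i/2}.\tag{3.4}$$

Let $H_i=\{\rho_{i-1}<\theta_i\wedge\tau\}$. On $H_i$, call $[\rho_{i-1},\theta_i\wedge\tau)$ the $i$th *run*. During this run $Y+m_i$ is a nonnegative local martingale. Put
$$a_i=\mathbf E[Y_{\rho_{i-1}}+m_i;\,H_i].$$
Then $a_0\le m_0$, and $a_i\le\mathbf E[Z_{i-1}]+m_i\mathbf P\{\rho_{i-1}<\infty\}$ for $i\ge1$. By (3.3) and (3.4),
$$\sum_{i\ge0}\big(a_i+\mathbf E[Z_i]\big)\le m_0+c.\tag{3.5}$$

Each time that enters the definition of $Y^*$ lies either in a run or in an interval $[\theta_i,\rho_i)$ with $\rho_i<\infty$. By the maximal inequality for nonnegative supermartingales, $Y$ exceeds $\lambda$ during the $i$th run with probability at most $a_i/\lambda$. Also $\mathbf P\{Z_i>\lambda\}\le\mathbf E[Z_i]/\lambda$. Thus (3.5) gives (3.1).

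On $\{B_\tau\in\Lambda\}$, the time $\tau$ is a contact time, so $\theta_i<\infty$ implies $\rho_i<\infty$. By (3.4) and the Borel–Cantelli lemma, there is almost surely a first $i$ with $\theta_i=\infty$. Then $Y$ is bounded below, and $Y_\tau$ exists.

Either $\tau$ is the end of the $i$th run, or $\tau=\rho_{i-1}$ and $Y_\tau^+\le Z_{i-1}$. For each fixed $i$, Fatou's lemma bounds the expectation on $H_i$ of the terminal value of $Y+m_i$ in that run by $a_i$. So (3.2) also follows from (3.5). ∎

*Proof of Theorem 1.1.* By scaling we may assume $\delta(z)=1$. We may also assume that $\Gamma$ meets $\partial D$. Take $f=f_z$, and apply Proposition 3.4 to a net containing $\Gamma$ with length at most $cL$.

For an integer $n\ge0$, consider the distribution of $B_\tau$ on the event $\{B_\tau\in\Gamma,\ n\le Y_\tau^+<n+1\}$. By Lemma 3.2 it has a density $p_n\le ce^n$. Hence $p=\sum p_n$ is the required density.

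For a suitable absolute $c_1$, the terms with $n\le\log p-c_1$ contribute at most $p/2$ to this sum. It follows that $\sum np_n\ge\frac12p\,(\log p-c_1)^+$. Therefore
$$\int_\Gamma p\log^+p\,ds\le c_1+2\,\mathbf E^z[Y_\tau^+;\,B_\tau\in\Gamma]\le c\log(2+L).$$

If $0<|E|\le1/2$, split $E$ according to whether $p\le|E|^{-1/2}$. This gives
$$h_D(z,E)\le|E|^{1/2}+\frac{2}{\log(1/|E|)}\int_\Gamma p\log^+p\,ds,$$
which implies (1.1). The remaining cases are immediate. ∎

## 4 Proof of Lemma 3.3

The plan is as follows. Apart from a set that the path is unlikely to visit, the region where $|f'|$ is large is covered by disks of small total radius. A path that enters one of these disks will probably stay close to it until it leaves $D$. If it reaches the net, it must then do so in a short subset of the boundary of one complementary component, and (2.7) makes this unlikely.

The delicate point is the exceptional set. The domain may leave a disk through infinitely many crosscuts, and we cover the parts beyond them one by one. For this we use a bound on a sum over crosscuts, which is what Proposition 2.1 supplies. Related covering statements, proved by other means, appear in [Ma, Po1].

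**Lemma 4.1.** *If $w\in D$ and $A\ge2$, then $f_w\big(D\setminus\Delta(w,A\delta(w))\big)$ can be covered by boundary disks whose radii sum to at most $cA^{-1/2}$.*

*Proof.* The circle $C=\partial\Delta(w,A\delta(w))$ meets $\mathbb C\setminus D$. So $C\cap D$ is the union of a possibly empty collection $\mathcal S$ of crosscuts. By (2.4), Proposition 2.1 and (2.2),
$$\sum_{\eta\in\mathcal S}\operatorname{diam}f_w(\eta)\le c\sum_{\eta\in\mathcal S}\mathbf P^w\{\sigma_\eta<\tau\}\le c\,\mathbf P^w\{\sigma_C<\tau\}\le c\,A^{-1/2}.$$
We may assume that the right side is less than $1/10$, since otherwise a single disk covering $\mathbb D$ will do.

Let $\Delta_\eta$ be the disk of radius $2\operatorname{diam}f_w(\eta)$ about an endpoint of $f_w(\eta)$. The set $\mathbb D\setminus\Delta_\eta$ is connected, contains $0$ and misses $f_w(\eta)$. So $\Delta_\eta$ contains $f_w(\eta)$ and everything that $f_w(\eta)$ separates from $0$.

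Now let $y\in D$ lie outside $C$. Join $w$ to $y$ in $D$ by a path that crosses $C$ transversally and finitely often. The number of crossings is odd, so some $\eta\in\mathcal S$ is crossed an odd number of times. This crosscut separates $y$ from $w$, and hence $f_w(y)\in\Delta_\eta$. ∎

**Lemma 4.2.** *Suppose that $\delta(z)=1$, $k>0$ and $A\ge2$. There are countably many points $w_i\in D$ with $\sum\delta(w_i)\le ce^{-k}$ such that Brownian motion from $z$ visits*
$$\{|f_z'|\ge e^k\}\setminus\bigcup_i\Delta(w_i,A\delta(w_i))$$
*before time $\tau$ with probability at most $cA^{-1/2}$.*

*Proof.* Let $\varphi=f_z^{-1}$. Mark a dyadic arc $I$ if $T_I$ contains a point $a_I$ with $|\varphi'(a_I)|\le e^{-k}$. Let $\mathcal I$ be the collection of maximal marked arcs, and put $w_I=\varphi(a_I)$ for $I\in\mathcal I$.

We have $\sum_{\mathcal I}\ell(I)\le1$, and $\delta(w_I)\le2\ell(I)e^{-k}$ by (2.1). The image of $\{|f_z'|\ge e^k\}$ under $f_z$ lies in $\bigcup_{\mathcal I}S_I$.

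Fix $I\in\mathcal I$. The automorphism $\psi=f_{w_I}\circ\varphi$ sends $a=a_I$ to $0$. For $x\in S_I$ and $y\in\mathbb T$,
$$|\psi(x)-\psi(y)|=\frac{(1-|a|^2)\,|x-y|}{|1-\bar ax|\,|1-\bar ay|}\ge\frac{|x-y|}{c\,(\ell(I)+|x-y|)}.$$
Consequently, if $\Delta$ is a boundary disk of radius $r$, then $S_I\cap\psi^{-1}(\Delta)$ lies in a boundary disk of radius $c\,r\,\ell(I)$. For small $r$ this follows from the displayed inequality. For the other values of $r$ we simply cover all of $S_I$.

Apply this to the disks given by Lemma 4.1 at $w_I$. We find that the points of $S_I$ which $\varphi$ maps outside $\Delta(w_I,A\delta(w_I))$ are covered by boundary disks of total radius at most $c\,\ell(I)A^{-1/2}$. Sum over $\mathcal I$ and use (2.4). ∎

*Proof of Lemma 3.3.* By scaling and (2.6), we may assume that $\delta(z)=1$ and $f=f_z$. We may also assume that $k$ is large and that $z\notin\Lambda$. Let $H$ be the event in the lemma.

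Apply Lemma 4.2 with $k-2$ in place of $k$ and with $A=e^{k/4}$. Let
$$\Delta_i=\Delta(w_i,A\delta(w_i)),\qquad\Delta_i^*=\Delta(w_i,2A^2\delta(w_i)),\qquad V=\bigcup_i\Delta_i^*.$$
The radii of the $\Delta_i^*$ sum to at most $s:=ce^{-k/2}$, which we may take to be less than $1$.

Let $\theta$ be the first time that $|f'(B_t)|\ge e^{k-2}$. Since $Y_0\ge-\log4$, we have $\theta<\sigma_\Lambda\le\tau$ on $H$. The probability that $\theta<\tau$ and $B_\theta$ lies in no $\Delta_i$ is at most $cA^{-1/2}$.

A point of $\Delta_i$ is within $2A\delta(w_i)$ of $\partial D$, and its distance from $\partial\Delta_i^*$ is at least $A^2\delta(w_i)$. By (2.2), a path started there leaves $\Delta_i^*$ by time $\tau$ with probability at most $cA^{-1/2}$. Hence
$$\mathbf P(H)\le c\,e^{-k/8}+\mathbf P(H'),\qquad H'=H\cap\{B_{\sigma_\Lambda}\in V\}.$$

Let $W$ be the component of $\mathbb C\setminus\Lambda$ containing $z$, so that $\sigma_\Lambda$ is the exit time from $W$. Write $d=\operatorname{dist}(z,\partial W)$ and $R=\operatorname{diam}\partial W$.

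**Case 1:** $R\le s^{1/4}$. We may assume that $\partial W$ meets some $\Delta_i^*$. That disk contains a point $\xi\in\partial D$, so $\partial W\subset\Delta(\xi,4s^{1/4})$. By (2.3), $\mathbf P(H')\le cs^{1/8}$.

**Case 2:** $R>s^{1/4}$ and $d\le s^{1/2}$. Since $k$ is large, $Y$ cannot rise by $k$ while the path is in $\Delta(z,1/2)$. So on $H$ the path leaves $\Delta(z,s^{1/4}/2)$ before hitting $\partial W$. By (2.2) with $K=\partial W$, we have $\mathbf P(H')\le cs^{1/8}$.

**Case 3:** $R>s^{1/4}$ and $d>s^{1/2}$. Since $\partial W$ is $c$-regular, $|\partial W\cap V|\le cs$. By (2.7),
$$\mathbf P(H')\le h_W(z,\partial W\cap V)\le c\,s^{\alpha/2}.$$

In each case the bound decays exponentially in $k$. ∎

## 5 Regular curves

Theorem 1.1 is now proved, and we turn to Theorem 1.2. In this section $\Gamma$ is $M$-regular.

We begin by localizing. Suppose that $\delta(z)=1$ and $R\ge2$. Let $\Gamma^{z,R}$ be the union of $\Gamma\cap\overline{\Delta(z,R)}$ and $\partial\Delta(z,R)$. If $\Gamma$ lies entirely inside the open disk, add a radius that meets it. The result is a continuum that meets $\mathbb C\setminus D$ and has length at most $(M+8)R$.

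**Proposition 5.1.** *There exists $c_2<\infty$ such that, with $b=c_2\log M$, for all $f$, $z\in D$ and $\lambda\in\mathbb R$,*
$$\mathbf P^z\{B_t\in\Gamma\text{ and }Y_t-Y_0\ge\lambda\text{ for some }t<\tau\}\le e^{1-\lambda/b}.$$

*Proof.* Fix $f$, and let $u(\lambda)$ be the supremum of the left side over $z$. Given $z$, rescale so that $\delta(z)=1$. Let $\Lambda$ be a net containing $\Gamma^{z,R}$ with $|\Lambda|\le cMR$, where $R$ will be chosen below.

Let $\theta$ be the first time that $Y_t-Y_0=b$. If the path leaves $\Delta(z,R)$ before $\theta$, let $\rho$ be that exit time. Otherwise let $\rho$ be the first contact time at or after $\theta$. In both cases the path stays in the disk during $[0,\rho\wedge\tau)$, because the circle belongs to $\Lambda$.

For $\lambda>b$, the event in the proposition cannot occur before time $\rho$. Its probability is therefore at most
$$\mathbf E^z[u(\lambda-X);\,\rho<\tau],\qquad X=Y_\rho-Y_0.\tag{5.1}$$

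By (2.2), (2.6) and (3.1), for large $b$,
$$\mathbf P^z\{\rho<\tau\}\le c\,R^{-1/2}+c\,e^{-b/4}+c\,b^{-1}\log(MR).$$
Choose the absolute constant $R$, and then $c_2$, so that this is at most $1/8$. Lemma 3.3 at time $\theta$ gives $\mathbf P^z\{\rho<\tau,\ X>b+k\}\le ce^{-\beta k}$. After increasing $c_2$ if necessary,
$$\mathbf E^z[e^{X/b};\,\rho<\tau]\le e\left(\frac18+\frac cb\int_0^\infty e^{k/b-\beta k}\,dk\right)\le\frac12.$$

Let $v(\lambda)=e^{1-\lambda/b}$ and $a=\sup_\lambda(u(\lambda)-v(\lambda))^+\le1$. For $\lambda\le b$ we have $u\le1\le v$. For $\lambda>b$, (5.1) gives $u(\lambda)\le v(\lambda)/2+a/8$. Hence $a\le a/8$, so $a=0$. ∎

The next lemma converts hitting probabilities into lengths.

**Lemma 5.2.** *Let $f=f_z$, and for $n\in\mathbb Z$ let $\Gamma_n=\{w\in\Gamma\cap D:e^n\le|f'(w)|\le e^{n+1}\}$. Then*
$$\int_{\Gamma_n}|f'|\,ds\le c\,M\,\mathbf P^z\{\sigma_{\Gamma_n}<\tau\}.$$

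*Proof.* Let $G(x,w)=-\log|f_x(w)|$ be the Green's function. For a compact set $K\subset\Gamma_n$, define
$$U(x)=\int_K\frac{G(x,w)}{\delta(w)}\,ds(w).$$
Because $\Gamma$ is regular, $U$ is bounded and continuous. It is harmonic off $K$, and $U(B_t)\to0$ as $t\uparrow\tau$. Writing $\bar U=\sup_KU$, we get from optional stopping that
$$U(x)\le\bar U\,\mathbf P^x\{\sigma_K<\tau\},\qquad x\in D.\tag{5.2}$$
By (2.1), $\delta(w)|f'(w)|\le2G(z,w)$, and so $\int_K|f'|\,ds\le2U(z)$. It is therefore enough to show that $\bar U\le cM$.

Fix $x\in K$. By (2.2) and (5.2), the part of $K$ outside $\overline{\Delta(x,R\delta(x))}$ contributes at most $cR^{-1/2}\bar U$ to $U(x)$. Choose an absolute $R$ for which this is at most $\bar U/2$.

If $w\in K$ and $|w-x|\ge\delta(x)/2$, then $|f_x(w)|$ is bounded below by Koebe's theorem. Thus
$$G(x,w)\le c\,\frac{(1-|f(x)|^2)(1-|f(w)|^2)}{|1-\overline{f(x)}f(w)|^2}\le c\,\frac{1-|f(w)|^2}{1-|f(x)|^2}\le c\,\frac{\delta(w)}{\delta(x)}.$$
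The last step uses (2.1) and $|f'(w)|\asymp|f'(x)|$.

If instead $|w-x|<\delta(x)/2$, then $\delta(w)\asymp\delta(x)$ and $G(x,w)\le c+\log(\delta(x)/|w-x|)$.

By regularity, the part of $K$ in $\overline{\Delta(x,R\delta(x))}$ therefore contributes at most $cM$. We conclude that $\bar U\le cM+\bar U/2$. ∎

*Proof of Theorem 1.2.* The length of $f(\Gamma\cap D)$ is unchanged by scaling, so it suffices to prove (1.2). Let $z=f^{-1}(0)$ and $q_n=\mathbf P^z\{\sigma_{\Gamma_n}<\tau\}$.

Since $Y_0\le0$, Proposition 5.1 gives $q_n\le e^{1-n/b}$ for $n\ge0$.

For $n<0$, apply (2.2) and Lemma 3.1 to $\Gamma^{z,R}$. This gives $q_n\le cR^{-1/2}+cMRe^n$ for every $R\ge2$. Optimizing in $R$, we get $q_n\le1\wedge c(Me^n)^{1/3}$.

If $0\le\epsilon\le1/(2b)$, Lemma 5.2 now yields
$$\int_{\Gamma\cap D}|f'|^{1+\epsilon}\,ds\le c\,M\Big(\sum_{n<0}q_n+\sum_{n\ge0}e^{-n/(2b)}\Big)\le c\,M\log M.\qquad∎$$

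*Proof of Corollary 1.3.* By (2.4), the expected number of crosscuts visited from any starting point $w$ is at most
$$c\sum_\eta\operatorname{diam}f_w(\eta)\le c\,|f_w(\Gamma\cap D)|\le c\,M\log M.$$
Apply the strong Markov property at the first visit to $\Gamma\cap D$. ∎

## 6 Examples

We prove Theorem 1.4 using a lacunary series and its dyadic martingale, a standard source of examples in this subject [Ma, Po2]. Let
$$g(x)=\gamma\sum_{k\ge0}x^{2^k},\qquad\varphi(0)=0,\qquad\varphi'=e^{-g},$$
where $\gamma>0$ is a small absolute constant. We have $(1-|x|^2)|g'(x)|\le c\gamma$. By Becker's criterion [Be], $\varphi$ is univalent on $\mathbb D$ and extends to a quasiconformal, hence quasisymmetric, homeomorphism of $\mathbb C$.

For a dyadic arc $I$ of generation $n$, let $m(I)$ be the mean over $I$ of $\gamma\sum_{k<n}\cos(2^k\theta)$. Since $\cos(2^n\theta)$ has mean zero on $I$, the values of $m$ along a uniformly random descent through the dyadic arcs form a martingale starting at $0$. Summing geometric series shows that $|\operatorname{Re}g-m(I)|\le c$ on $T_I$. It also shows that the increments of $m$ are at most $1/2$ in absolute value if $\gamma$ is small.

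Put $d(I)=\ell(I)e^{-m(I)}$. Since $e^{1/2}<2$,
$$\operatorname{diam}\varphi(S_I)\asymp|\varphi(\partial T_I)|\asymp|\varphi(\mathbb D\cap\partial S_I)|\asymp d(I).\tag{6.1}$$

Descending $j$ times while keeping the same left endpoint raises $m$ by at least $\gamma j-c$. Hence, for $\lambda\ge2$ and from any starting arc,
$$\text{the mean time for }m\text{ to leave an interval of length }2\lambda\text{ is at most }e^{c\lambda}.\tag{6.2}$$

*Proof of Theorem 1.4(a).* Let $2\le\mu\le\lambda$. Let $\mathcal T$ consist of the arcs $I$ such that $-\mu<m<\lambda$ on $I$ and all its ancestors. Call $J$ *terminal* if it is not in $\mathcal T$ but its parent is. Let $Q$ be the interior of $\bigcup_{I\in\mathcal T}T_I$. This is a starlike domain. Put $D=\varphi(Q)$, so that $\delta(0)\asymp1$.

By (6.2), the total length of the arcs of $\mathcal T$ of generation $n$ tends to zero. Since $d(I)\le e^\mu\ell(I)$ on $\mathcal T$, both $\partial Q\cap\mathbb T$ and its image have length zero. The rest of $\partial Q$ lies on the sets $\partial S_J$ with $J$ terminal.

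Let $E$ be the image of the part of $\partial Q\cap\mathbb D$ lying on terminal boxes with $m(J)\ge\lambda$. By (6.1),
$$|\partial D|\le c\,e^\mu,\qquad|E|\le c\,e^{-\lambda}.$$

Let $X$ be the exit point from $Q$ of Brownian motion started at $0$, and choose a terminal arc $J_X$ with $X\in\partial S_{J_X}$. The function $\operatorname{Re}g$ is bounded on $Q$, so $\mathbf E[\operatorname{Re}g(X)]=0$.

By (2.4), the part of $\partial S_J$ at distance comparable to $2^{-j}\ell(J)$ from $\mathbb T$ is hit with probability at most $c2^{-j}\ell(J)$. On that part, $|\operatorname{Re}g-m(J)|\le c+j$. Summing over $j$ and $J$ gives $|\mathbf E[m(J_X)]|\le c$.

Now $m(J_X)$ either lies in $[\lambda,\lambda+1]$ or is at most $-\mu$. It follows that
$$h_D(0,E)\ge\frac{\mu-c}{\lambda+\mu+1}.$$
Rescale so that $\delta(0)=1$, and take $\mu=\log L-c$ and $\lambda=\log(1/t)+c$. ∎

*Proof of Theorem 1.4(b).* Here $D=\varphi(\mathbb D)$ and $f=\varphi^{-1}$. Let $m^*(I)$ be the maximum of $m$ over $I$ and its ancestors. Given $\lambda\ge4$, let $\mathcal T$ consist of the arcs $I$ such that $m>m^*-\lambda$ on $I$ and all its ancestors. For an integer $j\ge0$, let $\mathcal R_j$ be the set of arcs of $\mathcal T$ at which $m$ is at least $j$ for the first time.

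A descent from an arc of $\mathcal R_j$ reaches $\mathcal R_{j+1}$ unless $m$ first falls to $j+1-\lambda$ or below. By optional stopping, such a fall has probability at most $2/\lambda$. So
$$\sum_{I\in\mathcal R_j}\ell(I)\ge(1-2/\lambda)^j.\tag{6.3}$$

Fix $I\in\mathcal T$, and group its descendants $J\in\mathcal T$ according to the integer part $j$ of $m^*(J)$. In each nonempty group we have $j\ge m(I)-1$ and $j-\lambda<m(J)<j+1$. Using (6.2) and summing over $j$, we get
$$\sum_{J\in\mathcal T,\ J\subset I}d(J)\le e^{c_3\lambda}d(I),\qquad\sum_j\ \sum_{J\in\mathcal R_j,\ J\subset I}d(J)\le c\,d(I).\tag{6.4}$$
The second bound holds because the arcs of each $\mathcal R_j$ have disjoint interiors.

Given a large integer $M$, take $\lambda=c_3^{-1}\log M$. Consider the arcs $I\in\mathcal T$ of generation at most $N$. Let $K$ be the union of the sets $\partial T_I$, together with $M$ equally spaced radial segments across $T_I$ whenever $I\in\mathcal R_j$ for some $j\ge1$. Then $\Gamma=\varphi(K)$ is a continuum. By (6.1) and (6.4),
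$$|\varphi(K\cap S_I)|\le c\,M\,d(I)\qquad\text{for every dyadic }I.$$

We check that $\Gamma$ is $cM$-regular. It suffices to consider a disk $\Delta(\varphi(x),r)$ with $x\in K$. Let $t$ be the radius of the smallest closed disk about $x$ that contains its preimage.

If $t\le(1-|x|)/2$, then $K$ has length at most $cMt$ in that disk, and $|\varphi'|\le cr/t$ there. Otherwise, the part of that disk in $\mathbb D$ is covered by boundedly many boxes $S_I$ that meet it and have $\ell(I)\asymp t\wedge1$. Quasisymmetry gives $d(I)\le cr$ for these boxes. In both cases $|\Gamma\cap\Delta(\varphi(x),r)|\le cMr$.

Finally, (6.3) shows that
$$\lim_{N\to\infty}\int_\Gamma|f'|^{1+\epsilon}\,ds=\lim_{N\to\infty}\int_Ke^{\epsilon\operatorname{Re}g}\,ds\ge c^{-1-\epsilon}M\sum_{j\ge1}e^{\epsilon j}(1-2/\lambda)^j.$$
When $\epsilon=0$ this is at least $M\lambda/c$, and when $\epsilon\ge4/\lambda$ it is infinite. Rescaling so that $\delta(0)=1$ and changing $M$ by a constant factor completes the proof. ∎
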